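\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{The constant of interpolation in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Carleson's condition is sufficient for interpolation by bounded
holomorphic functions in every convex domain in $\C^n$. This answers, for
convex domains, a question of Berndtsson, Chang and Lin. The solution is given
by a version of Peter Jones' formula, and its norm has the optimal order
$\delta^{-1}\log(e/\delta)$. The same holds in strongly pseudoconvex domains
and in the unit ball of $L^p$, $1<p<\infty$.
\end{abstract}
\maketitle

Let $\Omega$ be a domain in $\C^n$, or in a complex Banach space, and let
$Z=(z_j)$ be a finite or infinite sequence of distinct points of $\Omega$. The
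constant of interpolation $M(Z)$ is the least $M\le+\infty$ such that the
problem
\[
f(z_j)=\xi_j,\quad j=1,2,\ldots
\]
has a solution $f\in H^\infty(\Omega)$ with $\|f\|_\infty\le M$ whenever
$\sup_j|\xi_j|\le 1$. It is $+\infty$ if no finite $M$ will do, and $Z$ is
called interpolating if $M(Z)<\infty$. We wish to estimate $M(Z)$ in terms of
the pseudohyperbolic distance
\[
\rho(z,w)=\sup\{|f(z)|:\ f:\Omega\to\D \text{ holomorphic},\ f(w)=0\},
\]
where $\D$ is the unit disc. We put
\[
\delta_j=\prod_{k\ne j}\rho(z_j,z_k),\qquad \delta(Z)=\inf_j\delta_j,\qquad
c_H(Z)=\sup_j\sum_k\frac{1-\rho(z_j,z_k)^2}{\delta_k}.
\]
The inequality $\delta(Z)>0$ is Carleson's condition, and $c_H(Z)$ is Havin's
characteristic. Since $1-\rho^2\le 2\log(1/\rho)$, we have
\begin{equation}\label{havin}
c_H(Z)\le \frac{1+2\log(1/\delta(Z))}{\delta(Z)}.
\end{equation}

In the disc or the half-plane these quantities determine $M(Z)$ rather
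precisely. Carleson \cite{Car58} showed that $Z$ is interpolating exactly when
$\delta(Z)>0$, and Havin \cite{Koo98} that $M(Z)$ is comparable to $c_H(Z)$.
By optimizing an interpolation formula of Jones \cite{Jon83}, Nicolau,
Ortega-Cerd\`a and Seip \cite{NOS04} obtained
\begin{equation}\label{disc}
c_H(Z)\le M(Z)\le 2e\,c_H(Z).
\end{equation}
In the resulting bound in terms of $\delta(Z)$, the factor $2e$ has recently
been lowered to $e$ \cite{SC26}.

Much less is known in several variables. Berndtsson \cite{Ber85} adapted Jones'
formula to the ball and proved that Carleson's condition is sufficient there,
although no longer necessary. His theorem remains true in the ball of a Hilbert
space; see \cite{Mir16}. Berndtsson, Chang and Lin \cite{BCL87} proved
sufficiency in the polydisc and asked whether it holds in general domains. Both
proofs depend on explicit expressions for $\rho$. A recent account of the
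question is given by Maletzki \cite{Mal26}, who shows that the much stronger
condition $\sum_j(1-\delta_j)^{1/3}<\infty$ suffices in full generality.

Our aim is to answer the question for all convex domains. We prove that the
upper bound in \eqref{disc} holds in each of them, with $2e$ replaced by a
constant depending only on the dimension. No smoothness, strict convexity or
symmetry is required. There are two main steps. First, we replace the ordering
of the points in Jones' formula by a condition on pairs of points. Second, we
verify this condition without knowing $\rho$, by means of a refinement of
Lempert's theorem \cite{Lem81,Lem82}.

We will use the following standard facts. A uniformly bounded net of
holomorphic functions has a pointwise convergent subnet with a holomorphic
limit; in particular, the supremum defining $\rho$ is attained. The function
\[
d(z,w)=\log\frac{1+\rho(z,w)}{1-\rho(z,w)},
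\]
which is twice the Carath\'eodory distance, satisfies the triangle inequality
and does not increase under holomorphic maps. We have
$e^{-d}\le 1-\rho\le 2e^{-d}$. Finally, Harnack's inequality
$\re F(z)\le e^{d(z,w)}\re F(w)$ holds for holomorphic $F$ with $\re F>0$.

We start with the formula. Say that $\Omega$ has \emph{property} (J) with
constant $A\ge1$ if for all $z,w\in\Omega$ there are a weight
$\omega_z:\Omega\to(0,1]$ and holomorphic functions $P_z$ and $G_{z,w}$ on
$\Omega$, with $\re G_{z,w}\ge0$, such that
\begin{gather}
P_z(z)=1,\qquad |P_z|\le A\,\omega_z, \tag{J1}\\
\re(G_{z,w}+G_{w,z})\ge\omega_z\omega_w,\qquad
\re G_{z,w}(z)\le A\,e^{-d(z,w)}. \tag{J2}
\end{gather}
We may always take $G_{z,z}=1$. Condition (J2) says that the overlap of the
peaks at $z$ and $w$ can be shared between the two points so that neither pays
more than $Ae^{-d(z,w)}$.

Assume (J) and let $Z$ be finite with $\delta(Z)>0$. Multiplying extremal
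functions for the pairs $z_j,z_k$, we get $B_j$ with $|B_j|\le1$,
$B_j(z_j)=\delta_j$, and $B_j(z_k)=0$ for $k\ne j$. With $a=1/(Ac_H(Z))$, set
\begin{equation}\label{formula}
G_j=\sum_k\frac{G_{z_j,z_k}}{\delta_k},\qquad
f_j=\frac{B_j}{\delta_j}\,P_{z_j}^3\exp\bigl(-a(G_j-G_j(z_j))\bigr).
\end{equation}
Then
\begin{equation}\label{dual}
f_j(z_j)=1,\qquad f_j(z_k)=0\quad (k\neq j).
\end{equation}
Fix $x\in\Omega$ and write $U_j=\re G_j(x)$ and $\omega_j=\omega_{z_j}(x)$. By
(J2), $a\re G_j(z_j)\le1$, so that
\[
|f_j(x)|\le eA^3\,\omega_j^3\,e^{-aU_j}/\delta_j.
\]
For $s>0$ and $0<\lambda<1$, let $S=\{j: U_j\le s,\ \omega_j>\lambda\}$ and
$m(s,\lambda)=\sum_{j\in S}1/\delta_j$. Symmetrizing in $j$ and $k$, we find
\[
s\,m(s,\lambda)\ge\sum_{j\in S}\frac{U_j}{\delta_j}
\ge\sum_{j,k\in S}\frac{\re G_{z_j,z_k}(x)}{\delta_j\delta_k}
\ge\frac{\lambda^2}{2}\,m(s,\lambda)^2 .
\]
Hence $m(s,\lambda)\le 2s/\lambda^2$, and
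\[
\sum_j\frac{\omega_j^3e^{-aU_j}}{\delta_j}
=\int_0^\infty\!\!\int_0^1 3\lambda^2\,ae^{-as}\,m(s,\lambda)\,d\lambda\,ds
\le\frac 6a .
\]
We arrive at the estimate
\begin{equation}\label{jones}
\sup_{x\in\Omega}\sum_j|f_j(x)|\le 6eA^4\,c_H(Z).
\end{equation}
The characteristic $c_H$ does not increase when points are removed. Passing to
a limit along finite subsets, we therefore obtain \eqref{dual} and
\eqref{jones} for infinite $Z$ as well. The series $\sum_j\xi_jf_j$ solves the
interpolation problem. This is the first step in the proof of our main result.

\begin{thm}\label{main}
For each $n$ there is a constant $C_n$ with the following property. If $\Omega$
is a convex domain in $\C^n$ and $Z$ is a sequence in $\Omega$ with
$\delta(Z)>0$, then there are $f_j\in H^\infty(\Omega)$ satisfying
\eqref{dual} and $\sum_j|f_j|\le C_nc_H(Z)$. In particular,
\[
M(Z)\le C_n\,c_H(Z)\le C_n\,\frac{1+2\log(1/\delta(Z))}{\delta(Z)} .
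\]
The order of the last bound as $\delta(Z)\to0$ is best possible in every
bounded convex domain.
\end{thm}

It is enough to treat bounded domains. Indeed, for finite $Z$ we may replace
$\Omega$ by its intersection with a large ball, which does not increase
$c_H(Z)$, and use normal families. What remains is to show that bounded convex
domains have property (J) with $A$ depending only on $n$. We do this below,
and we take up sharpness at the end of the paper.

The theorem is invariant under biholomorphic maps. It thus covers all bounded
symmetric domains, such as the unit balls of matrices, and more generally all
bounded homogeneous domains, since these can be realized as convex Siegel
domains \cite{VGP63}. The method also reaches some domains which are not convex
or not finite-dimensional.

\begin{thm}\label{other}
Let $\Omega$ be either
\begin{enumerate}
\item[(i)] a bounded strongly pseudoconvex domain in $\C^n$ with $C^\infty$
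boundary, or
\item[(ii)] the open unit ball of a complex space $L^p(\mu)$, $1<p<\infty$.
\end{enumerate}
If $\delta(Z)>0$, there are $f_j\in H^\infty(\Omega)$ satisfying \eqref{dual}
and $\sum_j|f_j|\le Cc_H(Z)$. Here $C$ depends only on $\Omega$ in case
\textup{(i)}, and only on $p$ in case \textup{(ii)}.
\end{thm}

The lower bound in \eqref{disc} fails in several variables. It has the
following substitute, which extends to convex domains the necessary condition
of Varopoulos for the ball (see \cite{Var72,Ber85}).

\begin{thm}\label{nec}
If $Z$ is an interpolating sequence in a convex domain $\Omega\subset\C^n$,
then
\[
c_*(Z):=\sup_{z\in\Omega}\Bigl(\sum_j(1-\rho(z,z_j))^n\Bigr)^{1/n}
\le 6n\log\bigl(48n\,M(Z)^2\bigr).
\]
\end{thm}

Theorems \ref{main} and \ref{nec} combine into the chain
\[
\frac1{7\sqrt n}\exp\frac{c_*(Z)}{12n}\le M(Z)\le C_n\,c_H(Z).
\]
Call $Z$ separated if $\inf_{j\ne k}\rho(z_j,z_k)>0$. For a separated sequence
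in a convex domain, the condition
\begin{equation}\label{exponent}
\sup_j\sum_k(1-\rho(z_j,z_k))^s<\infty
\end{equation}
is therefore sufficient for interpolation when $s=1$ and necessary when $s=n$.
Our examples will show that neither exponent can be improved in these
estimates. We do not obtain a characterization of interpolating sequences for
$n>1$. We can, however, weaken the sufficient condition, even in the polydisc.
For a bounded convex domain, let $\|\cdot\|_z$ be the norm whose open unit ball
is $\{v: z+\lambda v\in\Omega \text{ for all } |\lambda|\le1\}$, and put
\[
\theta_z(x)=\frac1{1+\|x-z\|_z},\qquad
\kappa(z,w)=\sup_{x\in\Omega}\theta_z(x)\theta_w(x)\le 1 .
\]

\begin{thm}\label{local}
Let $Z$ be a separated sequence in a bounded convex domain in $\C^n$. If
\begin{equation}\label{loc}
\sup_j\sum_k(1-\rho(z_j,z_k))\,\kappa(z_j,z_k)^\nu<\infty
\end{equation}
for some integer $\nu\ge0$, then $Z$ is interpolating. Moreover, $M(Z)$ is
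bounded in terms of $n$, $\nu$, the separation and the supremum in
\eqref{loc}.
\end{thm}
\vspace{.2cm}

\textbf{Discs and functions}. In this part $\Omega$ is a bounded convex domain
in a complex Banach space $X$, and $N$ is a continuous seminorm on $X$.
Lempert's theorem says that if two points cannot be joined by a short analytic
disc, then some holomorphic function keeps them apart. We need a version in
which one of the points is replaced by a ball of $N$, and this ball is allowed
to cross the boundary of $\Omega$. The use of duality in the proof goes back to
Royden and Wong \cite{RWK11}, and the idea of defining $f$ as a zero of an
auxiliary function goes back to Lempert \cite{Lem81,Lem82}.

\begin{lem}\label{alt}
Let $z\in\Omega$, $y\in X$ and $0<r<r'<1$. Then at least one of the following
holds:
\begin{enumerate}
\item[(a)] there is a holomorphic $\varphi:\D\to\Omega$ with $\varphi(r')=z$
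and $N(\varphi(0)-y)<1$;
\item[(b)] there is a holomorphic $f:\Omega\to\D$ with $f(z)=r$ and
$|f(x)|\le N(x-y)$ for all $x\in\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (a) fails. Put $s=r/r'$, so that $r<s<1$, and let $K$ be the
circle $|\eta|=s$. In $C(K,X)$, consider the open convex set $\mathcal U$ of
functions with values in $\Omega$, and the convex set $\mathcal P$ of
$X$-valued polynomials $\psi$ with $\psi(r)=z$ and $N(\psi(0)-y)<1$. These sets
are disjoint. Indeed, a common element $\psi$ would map $|\eta|\le s$ into the
closed convex hull of $\psi(K)$, which lies in $\Omega$, and
$\varphi(\zeta)=\psi(s\zeta)$ would satisfy (a). By the Hahn--Banach theorem,
there are a continuous complex linear functional $\Lambda$ and a real $\gamma$
such that $\re\Lambda>\gamma$ on $\mathcal U$ and $\re\Lambda\le\gamma$ on
$\mathcal P$.

The set $\mathcal P$ is invariant under addition of polynomials vanishing at
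$0$ and $r$, so $\Lambda$ annihilates those polynomials. Hence there are
$\alpha,\beta\in X^*$ such that
\[
\Lambda\psi=\alpha(\psi(0))+\beta(\psi(r))
\]
for all polynomials $\psi$, and then for all $\psi$ holomorphic in $\D$. Taking
the supremum over $\mathcal P$, we get
\[
\re(\alpha(y)+\beta(z))+\sup_{N(v)<1}|\alpha(v)|\le\gamma .
\]
We cannot have $\alpha=0$, because the constant function $z$ belongs to
$\mathcal U$. After multiplying $\Lambda$ and $\gamma$ by a positive number,
we may thus assume that
\begin{equation}\label{margin}
|\alpha|\le N,\qquad \re(\alpha(y)+\beta(z))+1\le\gamma .
\end{equation}

For $\zeta$ on the unit circle $\T$, write the Poisson kernel as
\[
\Pi_\zeta(\eta)=\frac{\zeta}{\zeta-\eta}+\sum_{k\ge1}\zeta^k\bar\eta^k,
\]
and define
\[
h(x,\zeta)=\Lambda(\Pi_\zeta\, x)=\alpha(x)+\frac{\zeta}{\zeta-r}\,\beta(x)
+\sum_{k\ge1}\zeta^k\Lambda(\bar\eta^kx).
\]
The last series converges for $|\zeta|<1/s$, and we use this expression to
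extend $h$ meromorphically in $\zeta$. Since $\Omega$ is bounded,
$h_0(\zeta)=\inf_{x\in\Omega}\re h(x,\zeta)$ is a Lipschitz function on $\T$.
We claim that $\int h_0\,d\sigma\ge\gamma$, where $\sigma$ is normalized arc
length. Given $\varepsilon>0$, choose a finite continuous partition of unity
$(\chi_i)$ on $\T$ and points $x_i\in\Omega$ such that
$\re h(x_i,\cdot)\le h_0+\varepsilon$ on the support of $\chi_i$. The values of
$\psi=\sum_ix_i\int\Pi_\zeta\,\chi_i(\zeta)\,d\sigma(\zeta)$ are convex
combinations of the $x_i$. Thus $\psi\in\mathcal U$, and
\[
\gamma<\re\Lambda\psi=\sum_i\int\chi_i\re h(x_i,\cdot)\,d\sigma
\le\int h_0\,d\sigma+\varepsilon .
\]
This proves the claim.

By the claim and \eqref{margin}, the Lipschitz function
\[
h_0(\zeta)-1-\re\Bigl(\alpha(y)+\frac{\zeta}{\zeta-r}\,\beta(z)\Bigr)
\]
has nonnegative mean. After subtraction of the mean, it is the real part of a
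function $g$ in the disc algebra with $g(0)=0$. Consequently
\[
\Phi(x,\zeta)=h(x,\zeta)-\alpha(y)-\frac{\zeta}{\zeta-r}\,\beta(z)-g(\zeta)
\]
satisfies $\re\Phi\ge1$ on $\Omega\times\T$. Note also that
$\Phi(x,0)=\alpha(x-y)$ and that $\Phi(z,\cdot)$ has no pole. The function
\[
W(x,\zeta)=\frac{\zeta-r}{1-r\zeta}\,\Phi(x,\zeta)
\]
is holomorphic in $\Omega\times\D$ and continuous up to $\T$. On $\T$ it has
modulus at least $1$ and winding number $1$. Hence $W(x,\cdot)$ has exactly one
zero $f(x)$ in $\D$. This zero is simple, so $f$ is holomorphic by the implicit
function theorem. Since $W(z,r)=0$, we have $f(z)=r$. Finally, Jensen's formula
gives
\[
|f(x)|\le|W(x,0)|=r\,|\alpha(x-y)|\le N(x-y). \qedhere
\]
\end{proof}

We next play two points against each other. For $z,x\in\Omega$, set
\[
\tau_z(x)=\exp d\Bigl(z,\frac{z+x}2\Bigr)\ge1 .
\]
The following lemma takes over the role of the ordering in Jones' formula. It
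shows that one of two given points can afford to damp a given region, without
telling us which one.

\begin{lem}\label{pair}
Let $z,w\in\Omega$ and $y\in X$. Suppose that $\tau_z\le T_1$ and
$\tau_w\le T_2$ on $\{x\in\Omega:N(x-y)<1\}$, where $T_1,T_2\ge1$. Then there
is a holomorphic function $G$ on $\Omega$ such that $\re G\ge0$,
$\re G(x)\ge1$ when $N(x-y)\le1/2$, and
\[
\min\bigl(\re G(z),\re G(w)\bigr)\le 9\,T_1T_2\,e^{-d(z,w)} .
\]
\end{lem}

\begin{proof}
Put $D=d(z,w)-\log(T_1T_2)$. If $D\le1$, take $G=1$. Otherwise define
$0<r<r'<1$ by
\[
\log\frac{1+r}{1-r}=D-1,\qquad \log\frac{1+r'}{1-r'}=D-\frac12 .
\]
Suppose that alternative (a) of Lemma \ref{alt} holds for both $z$ and $w$,
with discs $\varphi$ and $\psi$. We reverse the second disc and average:
\[
\zeta\longmapsto\frac12\Bigl(\varphi(\zeta)
+\psi\Bigl(\frac{r'-\zeta}{1-r'\zeta}\Bigr)\Bigr).
\]
This is a disc in $\Omega$ which sends $r'$ to $(z+\psi(0))/2$ and $0$ to
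$(w+\varphi(0))/2$. The triangle inequality yields
\[
d(z,w)\le\log\tau_z(\psi(0))+D-\tfrac12+\log\tau_w(\varphi(0))
\le d(z,w)-\tfrac12,
\]
which is absurd. Hence (b) holds for one of the two points, and we take
$G=3(1-f)/(1+f)$. Its real part is at least $1$ where $|f|\le1/2$, and its
value at the point in question is $3e^{1-D}\le9e^{-D}$.
\end{proof}
\vspace{.2cm}

\textbf{Convex domains}. We now verify (J) for a bounded convex domain
$\Omega\subset\C^n$. In this part $C$ denotes constants depending only on $n$.
The weights will be
\[
\omega_z=\theta_z^{2n+1}/\tau_z .
\]

We make two preliminary observations. First, let $x,y\in\Omega$ and
$\|x-y\|_z\le1/2$. The disc $\lambda\mapsto(y+z+2\lambda(x-y))/2$,
$\lambda\in\D$, lies in $\Omega$. Its values at $0$ and $1/2$ show that
\begin{equation}\label{slow}
d\Bigl(\frac{z+x}2,\frac{z+y}2\Bigr)\le\log3,\qquad
\tau_z(x)\le3\tau_z(y),\qquad \theta_z(x)\le\tfrac32\theta_z(y),
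\end{equation}
the last inequality being obvious. The same holds with $x$ and $y$
interchanged.

Second, given $z,w\in\Omega$, let $Y(z,w)$ be a maximal subset of $\Omega$
whose points are at mutual distance at least $1/4$ in the norm
$\max(\|\cdot\|_z,\|\cdot\|_w)$. This set is finite, and every point of
$\Omega$ is within $1/4$ of it. The points $y\in Y(z,w)$ with $\|y-z\|_z\le R$
and $\|y-w\|_w\le R$ form a set of diameter at most $2R$. Comparing volumes, we
see that there are at most $(16R+1)^{2n}$ of them. Summation over dyadic values
of $R$ gives
\begin{equation}\label{net}
\sum_{y\in Y(z,w)}\min(\theta_z(y),\theta_w(y))^{2n+1}\le C .
\end{equation}

To prove (J2), fix an unordered pair of distinct points $z,w$. For
$y\in Y(z,w)$ we apply Lemma \ref{pair} with
$N=2\max(\|\cdot\|_z,\|\cdot\|_w)$. By \eqref{slow}, we may take
$T_1=3\tau_z(y)$ and $T_2=3\tau_w(y)$. Call the resulting function $G^y$. Let
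$Y'$ consist of those $y$ for which $\re G^y(z)\le\re G^y(w)$, let $Y''$ be the
rest of $Y(z,w)$, and put
\[
G_{z,w}=C_0\sum_{y\in Y'}\omega_z(y)\omega_w(y)\,G^y,\qquad
G_{w,z}=C_0\sum_{y\in Y''}\omega_z(y)\omega_w(y)\,G^y .
\]
Each $x\in\Omega$ satisfies $N(x-y)\le1/2$ for some $y\in Y(z,w)$. By
\eqref{slow}, the first inequality in (J2) holds once $C_0=C_0(n)$ is large
enough. The second follows from \eqref{net}, because the factors $\tau$ cancel:
\[
\re G_{z,w}(z)\le81\,C_0\,e^{-d(z,w)}
\sum_{y\in Y'}(\theta_z(y)\theta_w(y))^{2n+1}\le Ce^{-d(z,w)} .
\]
The same estimate holds for $\re G_{w,z}(w)$.

We turn to (J1). The function $P_z$ will have two factors. The first comes from
supporting half-spaces, in the spirit of Frankel's normalization \cite{Fra91}.
Let $L_z$ be the set of complex linear functionals $\ell$ with
$\re\ell(x-z)\ge-1$ for all $x\in\Omega$. It is a compact neighbourhood of $0$
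in the dual space, and the separation theorem shows that
$\|v\|_z=\max_{\ell\in L_z}|\ell(v)|$. Choose $\ell_1,\ldots,\ell_n\in L_z$
whose determinant has maximal modulus. By Cramer's rule, every $\ell\in L_z$ is
a linear combination of them with coefficients of modulus at most $1$. Thus
\begin{equation}\label{basis}
\max_i|\ell_i(v)|\le\|v\|_z\le\sum_i|\ell_i(v)| .
\end{equation}
We also have
\begin{equation}\label{half}
|2+\lambda|\ge\max(1,|\lambda|)\ge\tfrac12(1+|\lambda|)
\quad\text{when } \re\lambda\ge-1 .
\end{equation}
It follows that
\[
Q_z(x)=\prod_{i=1}^n\frac2{2+\ell_i(x-z)}
\]
satisfies $Q_z(z)=1$ and $|Q_z|\le4^n\theta_z$.

This is not enough, since $\tau_z(x)$ may grow exponentially with $\|x-z\|_z$,
as it does in a long rectangle. To get the second factor, choose for each
$y\in Y(z,z)$ a holomorphic function $F_y$ on $\Omega$ with
\[
\re F_y>0,\qquad F_y(z)=1,\qquad F_y\Bigl(\frac{z+y}2\Bigr)=\tau_z(y).
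\]
The Cayley transform of an extremal function for $\rho$ will do. Set
\[
H(x)=\sum_{y\in Y(z,z)}\theta_z(y)^{2n+1}F_y\Bigl(\frac{z+x}2\Bigr).
\]
By \eqref{net}, $0<H(z)\le C$. Given $x$, we keep only a term with
$\|x-y\|_z\le1/4$. Harnack's inequality and \eqref{slow} then give
\[
\re H(x)\ge\tfrac13\,\theta_z(y)^{2n+1}\tau_z(y)
\ge C^{-1}\theta_z(x)^{2n+1}\tau_z(x).
\]
Therefore $P_z=Q_z^{4n+2}H(z)/H$ satisfies $P_z(z)=1$ and
$|P_z|\le C\omega_z$. This establishes (J), and with it the upper bounds in
Theorem \ref{main}.
\vspace{.2cm}

\textbf{Other domains}. We prove Theorem \ref{other} by verifying (J) in both
cases.

For (i) we use two known results. By the embedding theorem of Forn{\ae}ss
\cite{For76}, there are a holomorphic embedding $\Psi$ of a neighbourhood of
$\overline\Omega$ into some $\C^m$ and a smoothly bounded strongly convex
domain $\Omega'\subset\C^m$, with defining function $u'$, such that
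$u=u'\circ\Psi$ is a defining function for $\Omega$. By a theorem of
Kosi\'nski, Nikolov and \"Okten \cite[Theorem 1]{KNO23}, in any smoothly
bounded strongly pseudoconvex domain with defining function $u$, the quantity
$e^{d(z,w)/2}-1$ is comparable to
\begin{equation}\label{kno}
\frac{|\partial u(z)(z-w)|+|z-w|^2+|z-w|\,|u(z)|^{1/2}}{|u(z)u(w)|^{1/2}} .
\end{equation}
They state this with the boundary distance in place of $|u|$, and with the
normal at a nearest boundary point in place of $\partial u(z)$. Up to a bounded
factor, the latter change causes an error $O(|z-w|\,|u(z)|)$, which is absorbed
by the third term.

On $\overline\Omega$, $|\Psi(z)-\Psi(w)|$ is comparable to $|z-w|$, and
\[
\partial u'(\Psi(z))(\Psi(z)-\Psi(w))=\partial u(z)(z-w)+O(|z-w|^2).
\]
Applying \eqref{kno} in both domains, we find that
$d_\Omega(z,w)\le d_{\Omega'}(\Psi(z),\Psi(w))+C$. Composition with $\Psi$
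therefore transfers property (J) from $\Omega'$ to $\Omega$.

In case (ii) the volume count \eqref{net} is unavailable, but a single
functional controls $\tau_z$. Constants now depend only on $p$. For
$b,c\in\C$, let
\[
E(b,c)=|b+c|^p-|b|^p-p\re(|b|^{p-2}\bar b\,c),
\]
where $|b|^{p-2}\bar b$ means $0$ if $b=0$. This is comparable to
$|c|^2(|b|+|c|)^{p-2}$. Indeed, by homogeneity we may take $b=1$. Then $E$ is
positive for $c\ne0$, comparable to $|c|^2$ near $0$, and comparable to $|c|^p$
near infinity. Hence $E(b,\lambda c)\le CE(b,c)$ for $|\lambda|\le1$.

For $z,x\in\Omega$, put $t=1-\|z\|^p$ and
\[
\ell_z(v)=-\frac pt\int|z|^{p-2}\bar z\,v\,d\mu,\qquad
R_z(x)=1+|\ell_z(x-z)| .
\]
With $v=x-z$, we have
\[
0\le\int E(z,v)\,d\mu=\|x\|^p-\|z\|^p+t\re\ell_z(v)\le t\,(1+\re\ell_z(v)).
\]
Thus $\re\ell_z(x-z)\ge-1$. Moreover, for $|\lambda|\le1$,
\[
\|z+\lambda v\|^p=\|z\|^p-t\re\ell_z(\lambda v)+\int E(z,\lambda v)\,d\mu
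<1+CtR_z(x).
\]
Denote the right side by $1/s$. The disc $\lambda\mapsto s(z+\lambda v)$ lies
in $\Omega$, so $d(sz,s(z+x)/2)\le\log3$. If $y$ is either $z$ or $(z+x)/2$,
then $1-\|y\|\ge t/(2p)$, and the linear disc through $0$ and $y$ gives
\[
e^{d(y,sy)}\le2\Bigl(1+\frac{1-s}{1-\|y\|}\Bigr)\le CR_z(x).
\]
The triangle inequality now shows that $\tau_z\le CR_z^2$.

We take $\omega_z=R_z^{-5}$ and $P_z(x)=(2/(2+\ell_z(x-z)))^5$. Then (J1)
follows from \eqref{half}. For distinct $z,w$ and $k\ge0$, let
$V_k=\{x\in\Omega:\max(R_z(x),R_w(x))\le2^k\}$. We stop at the first $k$ for
which $V_k=\Omega$. If $V_k$ is nonempty, we apply Lemma \ref{pair} with any
$y\in V_k$ and $N=2^{-k-2}\max(|\ell_z|,|\ell_w|)$. We have $N(x-y)\le1/2$ on
$V_k$, while $R_z$ and $R_w$ are at most $5\cdot2^k$ where $N(x-y)<1$. So we
obtain $G^k$ with $\re G^k\ge0$, with $\re G^k\ge1$ on $V_k$, and with
$\re G^k\le C16^ke^{-d(z,w)}$ at one of the points $z,w$. We split the sum
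$\sum_k32^{1-k}G^k$ into $G_{z,w}$ and $G_{w,z}$ according to this point. The
second inequality in (J2) is then clear. The first holds because the least $k$
with $x\in V_k$ satisfies $2^{k-1}\le R_z(x)R_w(x)$. This proves
Theorem \ref{other}.
\vspace{.2cm}

\textbf{The necessary condition}. In proving Theorem \ref{nec}, we may assume
that $Z$ is finite. We may also assume that $\Omega$ is bounded, since the
pseudohyperbolic distances of an increasing exhaustion converge to $\rho$.

We normalize $dd^c$ so that $(dd^c\log|x|)^n$ is the unit mass at $0$, and we
recall three facts. First, if a plurisubharmonic function $u$ is locally
bounded outside a point $y$ and $u(x)\le\log|x-y|+O(1)$, then $(dd^cu)^n$ has
mass at least $1$ at $y$ \cite{Dem93}. Second, $\log\rho(z,\cdot)$ is the
pluricomplex Green function of $\Omega$, by Lempert's theorem. It tends to $0$
at the boundary, and its Monge--Amp\`ere measure is the unit mass at $z$
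\cite{Dem87}. Third, B{\l}ocki's inequality \cite{Blo93} states that
\begin{equation}\label{blocki}
\int_\Omega|g|^n(dd^cv)^n\le n!\,\|v\|_\infty^n\int_\Omega(dd^cg)^n
\end{equation}
if $g$ and $v$ are bounded, nonpositive and plurisubharmonic and $g$ tends to
$0$ at the boundary.

Write $M=M(Z)$ and choose $f_j$ satisfying \eqref{dual} with $|f_j|\le M$. Let
$\ell_{1j},\ldots,\ell_{nj}$ be the functionals in \eqref{basis} for $z=z_j$,
and set
\[
u(x)=\max_{i,j}\,\log\Bigl|\frac{f_j(x)}{M}\cdot
\frac{\ell_{ij}(x-z_j)}{2+\ell_{ij}(x-z_j)}\Bigr| .
\]
By \eqref{half}, $u\le0$. All the functions under the logarithm vanish on $Z$,
so $u(x)\le\log|x-z_j|+O(1)$ near $z_j$.

Let $D_j=\{x:\|x-z_j\|_{z_j}<1/(4M)\}$. By the Schwarz lemma,
$|f_k-f_k(z_j)|<1/2$ on $D_j$ for every $k$. Hence the sets $D_j$ are disjoint,
and \eqref{basis} gives
\[
u(x)\ge\log\frac{\|x-z_j\|_{z_j}}{6nM},\qquad x\in D_j .
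\]
Put $L=\log(48nM^2)$ and $v=\max(u,-L)$. In $D_j$, the functions $v$ and $u$
agree outside a compact set. By Stokes' theorem and the first fact,
$(dd^cv)^n$ has mass at least $1$ in $D_j$.

Now take $g=\max(\log\rho(z,\cdot),-1)$. By Stokes' theorem and the second
fact, $(dd^cg)^n$ has total mass $1$. For $x\in D_j$ we have
$d(x,z_j)\le\log 3$, whence
\[
|g(x)|\ge1-\rho(z,x)\ge e^{-d(z,x)}\ge\tfrac16(1-\rho(z,z_j)).
\]
Thus \eqref{blocki} yields $\sum_j(1-\rho(z,z_j))^n\le n!\,(6L)^n$, which
proves Theorem \ref{nec}.
\vspace{.2cm}

\textbf{The local condition}. For Theorem \ref{local} we may again assume that
$Z$ is finite. Here ``bounded'' will mean bounded in terms of the data listed
in the theorem. Replace $\omega_z$, $P_z$ and $G_{z,w}$ by
$\theta_z^\nu\omega_z$, $Q_z^\nu P_z$ and $\kappa(z,w)^\nu G_{z,w}$. Then (J1)
and (J2) persist with a new constant $A$, and the last inequality in (J2) gains
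the factor $\kappa(z,w)^\nu$. Use \eqref{formula} with all $B_j$ and $\delta_j$
replaced by $1$, and with $c_H(Z)$ replaced by the supremum in \eqref{loc}. The
proof of \eqref{jones} gives functions $F_j$ with $F_j(z_j)=1$ and
$\sum_j|F_j|\le C$, where $C$ is bounded. It remains to produce the zeros. We
do this by an elementary form of Varopoulos' theorem on unions of interpolating
sets \cite{Var71}.

Join $z_j$ and $z_k$ by an edge if $j\ne k$ and either $|F_j(z_k)|$ or
$|F_k(z_j)|$ exceeds $1/2$. For each $k$, at most $2C$ indices $j$ satisfy
$|F_j(z_k)|>1/2$. Every subgraph therefore has average degree at most $4C$, and
$Z$ splits into at most $4C+1$ classes containing no edges. Let $Z'$ be one of
these classes, and let the indices run over $Z'$. For a bounded integer $m$ we
have $\sum_{j\ne k}|F_j(z_k)|^m\le2^{1-m}C\le1/2$. The matrix
$(F_j(z_k)^m)_{k,j}$ then has an inverse of norm at most $2$ on $\ell^\infty$.
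Taking the corresponding combinations of the $F_j^m$, we get functions $f_j$
satisfying \eqref{dual} on $Z'$, with $\sum_j|f_j|\le2C^m$.

Let $z\in Z\setminus Z'$. Only boundedly many of these functions satisfy
$|f_j(z)|>1/2$. By separation, there is a function $b$ of bounded norm which
vanishes at the corresponding $z_j$ and has $b(z)=1$. The function
$b-\sum_jb(z_j)f_j^{m'}$ vanishes on $Z'$. For a suitable bounded integer $m'$,
it has bounded norm and modulus at least $1/2$ at $z$. We normalize it to be
$1$ at $z$. Finally, for each point of $Z$ we multiply the function $f_j$ from
its own class by one such function for each of the other classes. The products
satisfy \eqref{dual} on all of $Z$, and the sum of their moduli is bounded.
This proves Theorem \ref{local}.
\vspace{.2cm}

\textbf{Two examples}. Every bounded convex domain $\Omega\subset\C^n$ contains
a complex geodesic, that is, a holomorphic map $\varphi:\D\to\Omega$ which
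preserves $\rho$ \cite{Lem82,RWK11}. If $Z=\varphi(Z_0)$ with $Z_0\subset\D$,
then composition with $\varphi$ and \eqref{disc} give
\[
M(Z)\ge M(Z_0)\ge c_H(Z_0)=c_H(Z).
\]
For such sequences, Theorem \ref{main} determines $M(Z)$ up to the factor
$C_n$. Let in particular $Z_0$ be the conformal image of the sequence
$(ie^{k/\gamma})_{k\in\mathbb Z}$ in the upper half-plane. The computations in
\cite{NOS04} show that, as $\gamma\to\infty$,
\[
\delta(Z_0)=(4\pi+o(1))\,\gamma\,e^{-\pi^2\gamma/2},\qquad
M(Z_0)\ge(\tfrac12+o(1))\,e^{\pi^2\gamma/2}.
\]
Hence $M(Z)\ge(4/\pi+o(1))\,\delta(Z)^{-1}\log(1/\delta(Z))$, which completes
the proof of Theorem \ref{main}. We may instead take for $Z_0$ a separated
sequence which violates the Blaschke condition. Then $Z$ satisfies
\eqref{exponent} for every $s>1$ but is not interpolating.

For the second example, let $\Omega=\D^n$, where $\rho$ is the maximum of the
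distances between the coordinates. For $m\ge2$, let $Z_0$ consist of the $m$
points $(1-1/m)e^{2\pi ik/m}$, so that $\delta(Z_0)\ge1/e$, and put $Z=Z_0^n$.
Tensor products of the one-variable functions $f_j$ of Theorem \ref{main} show
that $M(Z)$ is bounded independently of $m$. On the other hand,
\[
\sum_j(1-\rho(0,z_j))^s=m^{n-s}.
\]
The exponent $n$ in Theorem \ref{nec} therefore cannot be lowered. If $n\ge2$,
then $\delta(Z)\to0$ as $m\to\infty$, because $1-\rho$ is comparable to
$|k|^{-2}$ for points whose indices differ by $k\ne0$ with $|k_i|\le m/2$. But
$\|v\|_z=m\max_i|v_i|$ for $z\in Z$, so that
$\kappa(z,w)\le(1+m\max_i|z_i-w_i|)^{-1}$ on $Z$, where $z_i$ and $w_i$ now
denote coordinates. Thus \eqref{loc} holds with $\nu=n+1$ uniformly in $m$, and
Theorem \ref{local} captures this example although Carleson's condition does
not.

\end{document}
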